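# The replica formula for generalized linear models and multilayer networks with orthogonally invariant weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting mutual information of Bayesian generalized linear models whose design matrix is orthogonally invariant with arbitrary spectrum. We do the same for networks of such layers of any depth. This proves the formulas predicted by Kabashima and by Gabrié et al., with no high-temperature assumption. As a special case we obtain the mutual information and minimum mean-square error (MMSE) predicted for linear models by Takeda–Uda–Kabashima and Tulino–Caire–Verdú–Shamai. All of these follow from one composition law for a Haar rotation. One step of its proof resembles the wide-window mechanism of spatially coupled orthogonal approximate message passing (OAMP).

## 1. Introduction

A signal $X\in\mathbb R^N$ is observed through $Y_j\sim P(\cdot\mid (AX)_j)$, where the known matrix $A$ has Haar-distributed singular vectors. Kabashima [2] predicted the limit of $I(X;Y\mid A)/N$ by the replica method; see also [3, Conjecture 2.1]. Reeves [4] and Gabrié et al. [5, Claim 1] conjectured formulas for networks of such layers. For additive Gaussian noise the prediction goes back to [6, 7].

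**Previous results.** To our knowledge, the predictions had been proved in the following cases.

- *I.i.d. matrices:* linear models [8, 9], generalized linear models [10], two layers [5], and any depth [11].
- *Matrices with an i.i.d. Gaussian factor:* linear models [12], and generalized linear models with a Gaussian prior [3].
- *General spectra:* fully Gaussian networks [4], and linear models under a high-temperature condition that restricts the spread of the spectrum [13].

Related work treats convex estimators [14], message-passing algorithms [15], and orthogonally invariant spin glasses without a planted signal [16, 17].

**What is new.** We prove the formula for every limiting spectrum of finite mean, every signal-to-noise ratio, general channels, and every finite tree of layers. The signal need not have independent coordinates.

**Method.** Takeuchi [1] builds a spatially coupled system from thin slices of Haar matrices, each acting on a much wider window. As the window widens, a slice behaves like an i.i.d. Gaussian matrix [1, Lemmas 7–8, Corollary 5]. A front moving through the slices then reaches the global minimum of a replica potential.

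Our proof has a similar feature: a window inside a single, uncoupled Haar matrix. A block of $\varepsilon N$ almost unobserved rows travels through the matrix. Rows behind it are seen through the true channel, and rows ahead of it through a Gaussian channel. One row is a thin slice of the window, so it behaves like a fresh Gaussian measurement. We then show that the global minimum of a potential is conserved as the window moves.

We use ideas from earlier work: adding one measurement at a time [8], Gaussian limits of projections [18], weak Gaussian side channels [10, 19], and the Hamilton–Jacobi viewpoint [11, 20]. Reeves [4] anticipated the roles of information densities and conditional central limit theorems.

## 2. Results

The letters $Z,G,\xi,\zeta$ denote standard Gaussian variables or vectors, independent of each other and of all sources and matrices. The dimension $N$ runs through any sequence tending to infinity.

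For a square-integrable random vector $V$ and side information $S$, define the information density
$$
\iota(V|S)=-\log\int e^{-|V+Z-y|^2/2+|Z|^2/2}\,P_{V|S}(dy).
$$
Its mean is $I(V;V+Z\mid S)$.

**Definition.** A sequence of sources $(X,S)$, with $X\in\mathbb R^N$, is *stable with power $\rho$ and profile $i$* if, in $L^1$,
$$
|X|^2/N\to\rho,\qquad \iota(\sqrt sX|S)/N\to i(s)\quad\text{for every }s\ge0 .
$$

I.i.d. pairs $(X_j,S_j)$ with $\mathbb EX_1^2<\infty$ are stable by the law of large numbers, with $i(s)=I(X_1;\sqrt sX_1+Z\mid S_1)$. Stationary ergodic signals of finite variance are stable by the Shannon–McMillan–Breiman theorem for densities [21].

An *activation* is a Borel function $\varphi$ with $\mathbb E\varphi(u,\xi,\zeta)^2\le C(1+u^2)$. Here $\xi$ is hidden noise and $\zeta$ is a public state. For $0\le v\le\rho$ let $M\sim\mathcal N(0,\rho-v)$ and $U=M+\sqrt v\,G$, and put
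$$
J_{\varphi,\rho}(t,v)=I\big(\varphi(U,\xi,\zeta);\ \sqrt t\,\varphi(U,\xi,\zeta)+Z\ \big|\ M,\zeta\big).
$$

**Theorem 1 (composition law).** *Let $(X,S)$ be stable with power $\rho>0$ and profile $i$. Let $O$ be an independent Haar orthogonal matrix and $X'_j=\varphi((OX)_j,\xi_j,\zeta_j)$. Then $(X',(S,O,\zeta))$ is stable, with power $\mathbb E\varphi(\sqrt\rho G,\xi,\zeta)^2$ and profile*
$$
t\mapsto\inf_{s\ge0}\ \sup_{0\le v\le\rho}\Big\{i(s)+J_{\varphi,\rho}(t,v)-\tfrac12\log(1+sv)\Big\}.\tag{1}
$$

A random matrix $A\in\mathbb R^{n\times N}$ is *right-invariant* if its law is unchanged by orthogonal multiplication on the right. It is *bi-invariant* if this holds on both sides. It *has spectrum $\mu$* if the empirical eigenvalue law of $A^{\mathsf T}A$ tends to $\mu$ in expected Wasserstein distance $W_1$, where $0<\bar\mu:=\int\lambda\,d\mu<\infty$. Matrices are independent of each other and of the source. Put
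$$
L_\mu(s,r,v)=\frac12\int\log\frac{1+r\lambda v}{1+sv}\,\mu(d\lambda).
$$

**Theorem 2 (generalized linear models).** *Let $(X,S)$ be as in Theorem 1. Let $A$ be bi-invariant with spectrum $\mu$ and $n/N\to\alpha\in(0,\infty)$. Draw $Y_j\sim P(\cdot|(AX)_j)$ independently, with values in a standard Borel space. Assume $D(P(\cdot|u)\|Q)\le C(1+u^2)$ for some probability measure $Q$. With $\tilde\rho=\rho\bar\mu/\alpha$,*
$$
\frac{I(X;Y|A,S)}N\to\inf_{s,r\ge0}\ \sup_{\substack{0\le v\le\rho\\0\le w\le\tilde\rho}}\Big\{i(s)+L_\mu(s,r,v)+\alpha I_P(w)-\frac\alpha2\log(1+rw)\Big\}.\tag{2}
$$
*Here $I_P(w)=I(U;Y_0|M)$, where $M\sim\mathcal N(0,\tilde\rho-w)$, $U=M+\sqrt wG$ and $Y_0\sim P(\cdot|U)$.*

The hypothesis covers every channel with finitely many outputs, including the noiseless perceptron. It also covers phase retrieval with Gaussian noise.

Next take a finite tree with root $0$, and write $a^-$ for the parent of a node $a$. Let $X^0=X$ and $X^a=\varphi_a(A_aX^{a^-},\xi^a)\in\mathbb R^{n_a}$. Here $A_a$ is bi-invariant with spectrum $\mu_a$, and $n_a/N\to\alpha_a\in(0,\infty)$. Set $\rho_0=\rho$ and
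$$
\tilde\rho_a=\rho_{a^-}\bar\mu_a\alpha_{a^-}/\alpha_a,\qquad \rho_a=\mathbb E\varphi_a(\sqrt{\tilde\rho_a}G,\xi)^2,
$$
and assume these are positive. We observe $\sqrt{t_a}X^a+Z^a$ at each node, with $t_a\ge0$.

**Theorem 3 (networks).** *Given $S$ and the matrices, the mutual information between $(X^a)_a$ and the observations, divided by $N$, tends to*
$$
\mathcal I(t)=\inf_{s_a,r_a\ge0}\ \sup_{v_a,w_a}\Big\{i(\hat t_0)+\sum_{a\ne0}\Big[\alpha_{a^-}L_{\mu_a}(s_a,r_a,v_a)+\alpha_aJ_{\varphi_a,\tilde\rho_a}(\hat t_a,w_a)-\frac{\alpha_a}2\log(1+r_aw_a)\Big]\Big\}.\tag{3}
$$
*Here $v_a\in[0,\rho_{a^-}]$, $w_a\in[0,\tilde\rho_a]$ and $\hat t_a=t_a+\sum_{b:\,b^-=a}s_b$. The normalized information density converges in $L^1$ to the same limit. If $t_a>0$ and $\partial\mathcal I/\partial t_a$ exists, the MMSE of $X^a$, divided by $N$, tends to $2\,\partial\mathcal I/\partial t_a$.*

For the linear model let $E(v)=\int v/(1+\lambda v)\,d\mu$. The R-transform of $\mu$ is given by $R(-E(v))=1/E(v)-1/v$ and $R(0)=\bar\mu$.

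**Theorem 4 (linear models).** *Let $X$ have i.i.d. coordinates with second moment $\rho\in(0,\infty)$. Let $Y=AX+Z$, where $A$ is right-invariant and its spectrum $\mu$ is not a point mass. Then*
$$
\frac{I(X;Y|A)}N\to\min_{0\le E\le E(\rho)}\Big\{i(R(-E))+\frac12\int_0^ER(-z)\,dz-\frac12ER(-E)\Big\}.\tag{4}
$$
*Every minimizer satisfies $E=2i'(R(-E))$. Suppose also that the minimizer $E_*$ is unique, $\mathbb EX_1^4<\infty$ and $\|A\|\le C$. Then $\mathbb E|X-\mathbb E[X|Y,A]|^2/N\to E_*$.*

**Comparison with the predictions.** Formula (4) is the potential of [6, 7]. The multilayer prediction is usually stated as a minimum over stationary points. By Lemma 2 below, a stationary inner variable is a global maximizer, so every stationary value in (3) is at least $\mathcal I(t)$. An interior optimizer with unique inner maximizers is itself stationary. The inf–sup form also covers boundary cases such as perfect recovery.

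For a layer of aspect ratio $\alpha$, put $\theta=rw/(1+rw)$. Stationarity in $r$ and $v$ gives $sv/(1+sv)=\alpha\theta$. In the notation of [5, Claim 1], twice the matrix term is
$$
-\tilde AV-\alpha A\tilde V+2\alpha\theta+(\alpha-1)\log(1-\theta)+\int\log\big(AV\lambda+(1-\theta)(1-\alpha\theta)\big)d\mu .
$$
The substitution $(\tilde A,\tilde V,A,V)=(s,\,w,\,r(1-\theta),\,v(1-\alpha\theta))$ turns this into $2L_\mu(s,r,v)-\alpha\log(1+rw)$, as in (3).

## 3. Preliminaries

We use two standard identities [22]. Suppose a vector is observed in Gaussian noise at signal-to-noise ratio (SNR) $\gamma$, with any side information, and has posterior covariance $\Sigma$. Then
$$
\partial_\gamma I=\tfrac12\mathbb E\operatorname{tr}\Sigma,\qquad \partial_\gamma\mathbb E\operatorname{tr}\Sigma=-\mathbb E\operatorname{tr}\Sigma^2.\tag{5}
$$
In particular, $I$ is nondecreasing and concave in $\gamma$.

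The law of $\iota(V|S)$ is unchanged if we apply an $S$-measurable linear isometry to $V$. It is also unchanged if we enlarge $S$ without changing the conditional law of $V$.

**Lemma 1.** *For $V,V'\in\mathbb R^d$, with the same $S$ and $Z$,*
$$
\mathbb E|\iota(V|S)-\iota(V'|S)|\le2\big(d\,\mathbb E|V-V'|^2\big)^{1/2}.
$$

*Proof.* Let $\Delta=V'-V$ and $V_r=V+r\Delta$. Let $(y,\delta)$ be a draw from the posterior of $(V_r,\Delta)$ given $(S,V_r+Z)$, and write $\langle\cdot\rangle$ for the average over this draw. Then
$$
\partial_r\iota(V_r|S)=\langle(V_r+Z-y)\cdot(\Delta-\delta)\rangle .
$$
By Bayes' rule, $V_r+Z-y$ has the law of $Z$, and $\delta$ has the law of $\Delta$. Apply Cauchy–Schwarz and integrate over $r\in[0,1]$. ∎

Thus stability survives perturbations with $\mathbb E|X-X'|^2=o(N)$. Also, uniformly in $v$,
$$
|J_{\varphi,\rho}(t,v)-J_{\varphi^\circ,\rho}(t,v)|\le2\sqrt t\,\|\varphi-\varphi^\circ\|_2,\tag{6}
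$$
where the norm refers to the law of $(\sqrt\rho G,\xi,\zeta)$.

In proving Theorem 1 we may absorb $\sqrt t$ into $\varphi$. So let $J(v)=J_{\varphi,\rho}(1,v)$ and $Y=\varphi(U,\xi,\zeta)+Z$, and define
$$
g(s,v)=J(v)-\tfrac12\log(1+sv),\qquad\Psi(s)=\max_{0\le v\le\rho}g(s,v),\qquad q(s,v)=\frac{v}{2(1+sv)}.
$$
Note that $\partial_sg=-q$ and that $q$ is strictly increasing in $v$. For $v>0$ put
$$
E(v)=\operatorname{mmse}(U|Y,M,\zeta),\qquad\sigma(v)=\frac1{E(v)}-\frac1v .
$$
We have $E(v)>0$ because the posterior of $U$ has a density. The quantity $\sigma$ is the extrinsic precision used in OAMP.

**Lemma 2.**
*(a) $J$ is continuous and nondecreasing. If $\varphi$ is $\Lambda$-Lipschitz, then $\Psi$ is constant on $[\Lambda^2,\infty)$.*

*(b) $\sigma$ is nonincreasing, and $\partial_vg(s,v)$ has the sign of $\sigma(v)-s$. Hence the maximizers of $g(s,\cdot)$ form a closed interval, which contains every critical point.*

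*Proof.* For $v>0$, knowing $M$ is equivalent to observing $U_\gamma=\sqrt\gamma U+Z'$, where $1/v=1/\rho+\gamma$. So $J(v)=h(Y|U_\gamma,\zeta)-h(Z)$ is nondecreasing in $v$. For Lipschitz $\varphi$,
$$
0\le J(v)-J(0)=I(U;Y|M,\zeta)\le I(U;Y|M,\zeta,\xi)\le\tfrac12\log(1+\Lambda^2v).
$$
This gives the claim about $\Psi$ and continuity at $0$. By (6), continuity at $0$ extends to all activations.

The chain rule gives $J(\rho)-J(v)=\frac12\log(1+\rho\gamma)-I(U;U_\gamma|Y,\zeta)$. Therefore
$$
g(s,v)=J(\rho)+I(U;U_\gamma|Y,\zeta)-\tfrac12\log(1+\rho\gamma+\rho s).
$$
By (5), $2\partial_\gamma g=E-(1/v+s)^{-1}$. This proves the sign statement and continuity for $v>0$. By (5) and Jensen's inequality, $\partial_\gamma E\le-E^2$. So $1/E-\gamma$ is nondecreasing in $\gamma$, which means that $\sigma$ is nonincreasing in $v$. ∎

## 4. The travelling window

In this section $\varphi$ is smooth and compactly supported, with Lipschitz constant $\Lambda$. We assume that $|X|^2=\rho N$ exactly and that $O$ is Haar on $SO(N)$. Write $U=OX$ and $B=\Lambda^2+1$.

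For $\theta=(k,b,s,h)$, with integers $k,b\ge0$, $k+b\le N$ and $s,h\in[0,B]$, set
$$
V^\theta_j=\begin{cases}\varphi(U_j,\xi_j,\zeta_j),&j\le k,\\ \sqrt h\,U_j,&k<j\le k+b,\\ \sqrt s\,U_j,&j>k+b,\end{cases}\qquad\quad \iota_\theta=\iota(V^\theta|S,O,\zeta).
$$
The middle block is the window. Our target $\iota_*$ is the case $k=N$. Since $\mathbb EU_j^2=\rho$, Lemma 1 gives
$$
\frac{\mathbb E|\iota_\theta-\iota_{\theta'}|}N\le C\Big(\frac{|k-k'|+|b-b'|}N+|s-s'|+|h-h'|\Big)^{1/2},\tag{7}
$$
where $C$ does not depend on the law of the source.

**Proposition 3.** *Suppose that $S$ is trivial, that $I(X;\sqrt sX+Z)/N\to i(s)$ for all $s$, and that*
$$
\kappa_N:=N^{-1/2}+N^{-1}\sup_\theta\mathbb E|\iota_\theta-\mathbb E\iota_\theta|\to0 .
$$
*Then $\mathbb E\iota_*/N\to\min_{s\ge0}\{i(s)+\Psi(s)\}$.*

For the proof, fix $\varepsilon\in(0,1)$ and put $\beta=1-\varepsilon$ and $b=\lfloor\varepsilon N\rfloor$. Let $\eta=1/\lceil\kappa_N^{-1/4}\rceil$. Then $\eta\to0$, $\kappa_N/\eta^2\to0$ and $N\eta\to\infty$.

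### 4.1 One row of the window is Gaussian

Fix $\tau\in[0,\beta)$ and $s\in(0,B)$, and let $k=\lfloor\tau N\rfloor$ and $p=b+1$. Let $D_h=(O,\zeta,V^\theta+Z)$ be the data for $\theta=(k,p,s,h)$. Let $T=(U_{k+1},\dots,U_{k+p})$, and let $\nu_h$ be the conditional law of $T_1$ given $D_h$.

**Lemma 4.** *There are sets $H_N\subset[0,\eta]$ with $|H_N|/\eta\to1$ and the following property. If $h_N\in H_N$, then every subsequence has a further subsequence along which*
$$
\nu_{h_N}\Rightarrow\mathcal N(M,v),\qquad M\sim\mathcal N(0,\rho-v),
$$
*for a constant $v\in[0,\rho]$. The convergence is in distribution, in the $W_2$ topology.*

*Proof.* **Concentration.** Realize the window observations as $hT+W_h$, where $W$ is a standard Brownian motion in $\mathbb R^p$. Let $m_h$ and $\Sigma_h$ be the posterior mean and covariance of $T$, and put $e_h=|T-m_h|^2$. Then $m_h$ is a martingale, and $|T|,|m_h|\le\sqrt{\rho N}$.

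By Itô's formula, the log-likelihood ratio of the window path given $D_0$ is
$$
\int_0^hm_y\cdot(T\,dy+dW_y)-\frac12\int_0^h|m_y|^2dy .
$$
Given $T$, it is $T\cdot W_h+h|T|^2/2$. Subtracting, and writing $\iota_h$ for $\iota_\theta$, we get
$$
\iota_h=\iota_0+\int_0^h(T-m_y)\cdot dW_y+\frac12\int_0^he_y\,dy.\tag{8}
$$

Split $[0,\eta]$ into $1/\eta$ intervals $[a,a']$ of length $\eta^2$, and let $\bar e$ be the average of $e_y$ over one of them. The stochastic integral over that interval has $L^2$ norm at most $\eta\sqrt{\rho N}$. So (8) gives
$$
\mathbb E|\bar e-\mathbb E\bar e|\le CN\kappa_N/\eta^2=o(N).
$$
For $h,y\in[a,a']$, the martingale property gives
$$
\mathbb E|e_h-e_y|\le4\sqrt{\rho N}\,\big(\mathbb E|m_h-m_y|^2\big)^{1/2}\le4\sqrt{\rho N}\,(\mathbb Ee_a-\mathbb Ee_{a'})^{1/2}.
$$
The differences $\mathbb Ee_a-\mathbb Ee_{a'}$ sum to at most $\rho N$. Hence the last bound, averaged over the intervals, is at most $4\rho N\sqrt\eta$. Finally, (5) gives $\int_0^\eta\mathbb E\operatorname{tr}\Sigma_h^2\,dh\le\rho N$.

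It follows that
$$
N^{-1}\mathbb E|e_h-\mathbb Ee_h|+N^{-2}\,\mathbb E\operatorname{tr}\Sigma_h^2\tag{9}
$$
tends to zero on average over $h\in[0,\eta]$. By Markov's inequality, we can choose $H_N$ on which it tends to zero uniformly.

**Gaussianity.** Take $h=h_N\in H_N$ and pass to a subsequence with $\mathbb Ee_h/p\to v\in[0,\rho]$. Drop the index $h$, and let $T'$ be a conditionally independent copy of $T$ given $D$. By (9),
$$
\mathbb E\big[((T-m)\cdot(T'-m))^2\big]=\mathbb E\operatorname{tr}\Sigma^2=o(N^2),
$$
$$
\mathbb E\big[(m\cdot(T-m))^2\big]\le\rho N(\mathbb E\operatorname{tr}\Sigma^2)^{1/2}=o(N^2).
$$
Also $|T|^2/p\to\rho$ in probability, since $U$ is uniform on the sphere. So the Gram matrix of $(m,T-m,T'-m)$, divided by $p$, tends in probability to $\operatorname{diag}(\rho-v,v,v)$.

Rotate the window rows of $O$ and the path $W$ by the same element of $SO(p)$. This preserves the joint law and leaves the posterior of $X$ unchanged. So $(m,T,T')$ is jointly rotation invariant. Its first coordinates therefore have the law of its inner products with an independent uniform unit vector $G/|G|$. Consequently
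$$
(m_1,\ T_1-m_1,\ T_1'-m_1)\Rightarrow(M,\sqrt vG_1,\sqrt vG_2).
$$

For bounded continuous $f$, let $\bar f(x)=\mathbb Ef(x+\sqrt vG_1)$. Then
$$
\mathbb E\big(\nu(f)-\bar f(m_1)\big)^2=\mathbb E\big[(f(T_1)-\bar f(m_1))(f(T_1')-\bar f(m_1))\big]\to0 .
$$
This proves the claim in the weak topology. Since $\mathbb E\int u^4d\nu\le3\rho^2$, the laws of $\nu$ are tight in $W_2$, so the claim holds there too. ∎

### 4.2 The equation of motion

Let $F_N(k,s,h)=\mathbb E\iota_{(k,b,s,h)}/N$. This is the normalized information that the observations carry about $(X,\xi)$, given $(O,\zeta)$. It is concave and nondecreasing in $s$. It is uniformly Lipschitz in $(k/N,s,h)$, by (5) and because one observation carries bounded information.

By Arzelà–Ascoli, any subsequence has a further subsequence along which
$$
F_N(\lfloor\tau N\rfloor,s,h)\to F(\tau,s)
$$
uniformly in $(\tau,s)\in[0,\beta]\times[0,B]$ and $h\le\eta$. The limit $F$ is Lipschitz, and it is concave and nondecreasing in $s$.

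Fix $\tau<\beta$ and $s\in(0,B)$ at which $\partial_sF$ exists. In the notation of §4.1, with fresh noise $Z'$, let
$$
c_N(x)=I(T_1;\sqrt xT_1+Z'|D_h),\qquad j_N=I(\varphi_*;\varphi_*+Z'|D_h),
$$
where $\varphi_*=\varphi(T_1,\xi_{k+1},\zeta_{k+1})$.

Raising the SNR of the last window coordinate from $h$ to $s$ turns $D_h$ into the model $(k,b,s,h)$. Adding the observation $\varphi_*+Z'$ instead gives the model $(k+1,b,s,h)$, with one extra observation of SNR $h$. The chain rule, (5), and rotation invariance within each Gaussian block therefore give, for $h<s$,
$$
\begin{aligned}N\big[F_N(k+1,s,h)-F_N(k,s,h)\big]&=j_N-c_N(s-h)+O(h),\\ \partial_sF_N(k,s,h)&=\frac{N-k-b}N\,c_N'(s-h).\end{aligned}\tag{10}
$$

Both $j_N$ and $c_N(x)$ are expectations of functionals of $\nu_h$. These functionals are $W_2$-Lipschitz by Lemma 1. They are uniformly integrable because $\mathbb E\int u^2d\nu_h=\rho$. Along any subsequence given by Lemma 4, we thus have
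$$
j_N\to J(v),\qquad c_N(x)\to\tfrac12\log(1+xv).
$$

Derivatives of convergent concave functions converge wherever the limit is differentiable. So the second line of (10) yields
$$
\partial_sF(\tau,s)=(\beta-\tau)\,q(s,v).\tag{11}
$$
This determines $v=v(\tau,s)\in[0,\rho]$, independently of $h_N$ and of the subsequence in Lemma 4. Hence the first line of (10) tends to $g(s,v(\tau,s))$, uniformly over $h\in H_N$.

Average that line over $h\in[0,\eta]$ and sum over $k$. For almost every $s$, the derivative $\partial_sF$ exists for almost every $\tau$. For such $s$ and all $\tau_1<\tau_2$, bounded convergence gives
$$
F(\tau_2,s)-F(\tau_1,s)=\int_{\tau_1}^{\tau_2}g(s,v(\tau,s))\,d\tau.\tag{12}
$$

### 4.3 The minimum is conserved

Define
$$
\Phi(\tau,s)=F(\tau,s)+(\beta-\tau)\Psi(s),\qquad K(\tau)=\min_{0\le s\le B}\Phi(\tau,s).
$$
We show that the Lipschitz function $K$ is constant. By (12), for almost every $s$,
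$$
\Phi(\tau_1,s)-\Phi(\tau_2,s)=\int_{\tau_1}^{\tau_2}\Gamma(\tau,s)\,d\tau,\qquad\Gamma(\tau,s):=\Psi(s)-g(s,v(\tau,s))\ge0.\tag{13}
$$
By continuity in $s$, it follows that $K$ is nonincreasing.

Fix $\tau_0\in(0,\beta)$. By Lemma 2(a), $\Phi(\tau_0,\cdot)$ has a minimizer $s_0\le\Lambda^2<B$. Let $[v_-,v_+]$ be the interval of maximizers of $g(s_0,\cdot)$. By the envelope theorem, the right derivative of $\Psi$ at $s_0$ is $-q(s_0,v_-)$. If $s_0>0$, its left derivative is $-q(s_0,v_+)$. Minimality of $s_0$ gives
$$
\partial_s^+F(\tau_0,s_0)\ge(\beta-\tau_0)\,q(s_0,v_-),
$$
$$
\partial_s^-F(\tau_0,s_0)\le(\beta-\tau_0)\,q(s_0,v_+)\quad\text{if }s_0>0 .
$$

Let $(\tau,s)\to(\tau_0,s_0)$ through points where (11) holds. By concavity and continuity of $F$, every limit point of $\partial_sF(\tau,s)$ is at least $\partial_s^+F(\tau_0,s_0)$. If $s_0>0$, it is also at most $\partial_s^-F(\tau_0,s_0)$. If $s_0=0$, then $v_+=\rho$ because $J$ is nondecreasing. In both cases, (11) shows that every limit point of $v(\tau,s)$ lies in $[v_-,v_+]$. Hence $\Gamma(\tau,s)\to0$.

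Apply (13) along admissible values $s\to s_0$. As $\tau\uparrow\tau_0$, we obtain
$$
0\le K(\tau)-K(\tau_0)\le\Phi(\tau,s_0)-\Phi(\tau_0,s_0)=o(\tau_0-\tau).
$$
So $K'=0$ almost everywhere, and $K(0)=K(\beta)$.

It remains to identify the endpoints. By (7), $F(\beta,s)$ is within $C\sqrt\varepsilon$ of every limit point of $\mathbb E\iota_*/N$ along our subsequence. Also by (7), $|F(0,s)-i(s)|\le C\sqrt\varepsilon$, since a known rotation does not affect a Gaussian channel. The minimum of $i+\Psi$ over $[0,\infty)$ is attained in $[0,B]$. Thus every limit point of $\mathbb E\iota_*/N$ is within $C\sqrt\varepsilon$ of $\min(i+\Psi)$. Letting $\varepsilon\to0$ proves Proposition 3. ∎

## 5. Proof of Theorem 1

### 5.1 Removing the concentration hypothesis

Keep the assumptions made at the start of §4, and let $(X,S)$ be stable. We reveal $o(N)$ nats about the source so that Proposition 3 applies conditionally.

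Given $(X,S)$, the variable $\iota_\theta$ is a smooth function of $(O,\xi,\zeta,Z)$. Let $y$ be a posterior draw of $V^\theta$ and put $\Xi=\langle|V^\theta+Z-y|\rangle$. As in Lemma 1, $\mathbb E\Xi^2\le N$. Both $V^\theta$ and its replicas are $C$-Lipschitz in $(\xi,\zeta)$ and $C\sqrt N$-Lipschitz in $O$, for the Hilbert–Schmidt norm. Differentiation gives
$$
|\nabla_{\xi,\zeta,Z}\,\iota_\theta|\le C(\Xi+|Z|),\qquad|\nabla_O\,\iota_\theta|\le C\sqrt N\,\Xi .
$$
The Poincaré constant is $1$ for Gaussian measure and at most $C/N$ on $SO(N)$ [23, Chapter 5]. Hence
$$
\mathbb E\operatorname{Var}(\iota_\theta\mid X,S)\le CN.\tag{14}
$$
Moreover $|\iota_\theta|\le C(N+|Z|^2)$, since $|V^\theta|\le C\sqrt N$.

Choose a dense sequence of limiting parameters $(k/N,b/N,s,h)$ that includes the target. Let $\theta_1,\theta_2,\dots$ be their versions at size $N$, rounding $k$ and $b$ down. Set
$$
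\mathcal L=\big(\lfloor\mathbb E[\iota_{\theta_l}|X,S]\rfloor\big)_{l\le\sqrt N}.
$$
This is a function of $(X,S)$. Each entry takes $O(N)$ values, so $H(\mathcal L)=o(N)$.

Let $\iota^{\mathcal L}$ denote any of our information densities with $\mathcal L$ added to the side information. By Bayes' rule,
$$
\iota^{\mathcal L}-\iota=\log P(\mathcal L|S)-\log P(\mathcal L|S,\text{data}).
$$
Therefore $\mathbb E|\iota^{\mathcal L}-\iota|\le2H(\mathcal L)=o(N)$. With (14), this shows that $\iota^{\mathcal L}_{\theta_l}$ is within $o(N)$ in $L^1$ of a function of $\mathcal L$. So for each $l$,
$$
\mathbb E\big|\iota^{\mathcal L}_{\theta_l}-\mathbb E[\iota^{\mathcal L}_{\theta_l}|S,\mathcal L]\big|=o(N).\tag{15}
$$
Stability likewise gives $\mathbb E[\iota(\sqrt sX|S,\mathcal L)\mid S,\mathcal L]/N\to i(s)$ in $L^1$.

Put all sizes $N$ on one probability space. Any subsequence has a further subsequence along which two things hold almost surely. First, (15) holds conditionally on $(S,\mathcal L)$, for every $l$. Second, the last convergence holds for every rational $s$.

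The bound (7) holds for each conditional law, so the first statement extends uniformly to all $\theta$. The second extends to all $s$ by (5). Thus the conditional laws of $X$ almost surely satisfy the hypotheses of Proposition 3.

It follows that $\mathbb E[\iota^{\mathcal L}_*|S,\mathcal L]/N\to\min(i+\Psi)$ almost surely, and in $L^1$ by boundedness. By (15) and the bound on $\iota^{\mathcal L}-\iota$, the same $L^1$ limit holds for $\iota_*/N$. Since the first subsequence was arbitrary, it holds along the whole sequence.

### 5.2 Removing the regularity assumptions

A Haar orthogonal matrix is a Haar element of $SO(N)$ times an independent $\operatorname{diag}(\pm1,1,\dots,1)$. Absorb this known sign into the source.

Let $X^\circ=\sqrt{\rho N}X/|X|$, chosen arbitrarily on the sphere if $X=0$. Then $\mathbb E|X-X^\circ|^2\le\mathbb E\big||X|^2-\rho N\big|=o(N)$. So $X^\circ$ is stable with profile $i$.

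The variable $U_1=(OX)_1$ is $|X|$ times a coordinate of an independent uniform unit vector. By Scheffé's lemma, it tends to $\mathcal N(0,\rho)$ in total variation. Since also $\mathbb EU_1^2\to\rho$, its square is uniformly integrable. Hence
$$
\mathbb Ef(U_1)\to\mathbb Ef(\sqrt\rho G)\quad\text{for every Borel }f\text{ with }|f(u)|\le C(1+u^2).\tag{16}
$$

Choose a smooth compactly supported $\varphi^\circ$ with $\|\varphi-\varphi^\circ\|_2\le\delta$. By (16) and the Lipschitz property of $\varphi^\circ$,
$$
\limsup N^{-1}\mathbb E|X'-\varphi^\circ(OX^\circ,\xi,\zeta)|^2\le\delta^2 .
$$
Apply §5.1 to $(X^\circ,\varphi^\circ)$, use Lemma 1 and (6), and let $\delta\to0$. This gives the profile (1).

Finally, $OX^\circ$ can be coupled with $\sqrt\rho G$ at $L^2$ distance $O(1)$. The law of large numbers then gives the power for $\varphi^\circ$, and letting $\delta\to0$ gives it for $\varphi$. ∎

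## 6. Proofs of Theorems 2 and 3

**A linear step.** Let $A$ be right-invariant with spectrum $\mu$. We claim that, in $L^1$,
$$
\frac{|AX|^2}N\to\rho\bar\mu,\qquad\frac{\iota(\sqrt rAX|S,A)}N\to\ell(r):=\inf_{s\ge0}\sup_{0\le v\le\rho}\{i(s)+L_\mu(s,r,v)\}.\tag{17}
$$

Choose a function $\lambda(\cdot)$ with $\lambda(\zeta_1)\sim\mu$. For $\varphi=\sqrt{\lambda(\zeta)}\,u$ we have $J_{\varphi,\rho}(r,v)=\frac12\int\log(1+r\lambda v)\,d\mu$. So Theorem 1 gives the limits in (17) for the vector $(\sqrt{\lambda(\zeta_j)}\,(OX)_j)_j$.

Replace $A$ by $AO'$, with $O'$ Haar and independent; this preserves its law. Write $A^{\mathsf T}A=Q^{\mathsf T}\operatorname{diag}(\lambda_j)Q$, with the $\lambda_j$ in the same order as the $\lambda(\zeta_j)$. Then $O=QO'$ is Haar and independent of $(A,\zeta)$. The vector $AO'X$ is a known isometric image of $(\sqrt{\lambda_j}(OX)_j)_j$. Finally,
$$
\mathbb E\sum_j\big(\sqrt{\lambda_j}-\sqrt{\lambda(\zeta_j)}\big)^2(OX)_j^2\le C\,\mathbb E\sum_j|\lambda_j-\lambda(\zeta_j)|=o(N),
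$$
because both empirical laws tend to $\mu$ in expected $W_1$. Lemma 1 proves (17).

**One layer.** Let $A$ be bi-invariant with $n/N\to\alpha$. By (17), $(AX,(S,A))$ is stable in dimension $n$, with power $\tilde\rho$ and profile $\ell/\alpha$. Multiplying $A$ on the left by an independent Haar matrix preserves its law. So Theorem 1 gives convergence of the output power and, in $L^1$,
$$
\frac{\iota(\sqrt t\,\varphi(AX,\xi)|S,A)}N\to\inf_{r\ge0}\sup_{0\le w\le\tilde\rho}\Big\{\ell(r)+\alpha J_{\varphi,\tilde\rho}(t,w)-\frac\alpha2\log(1+rw)\Big\}.\tag{18}
$$

**Proof of Theorem 2.** First let the outputs lie in a finite set of integers, and write $Y=\varphi(AX,\xi)$. By Fano's inequality, $H(Y_j\mid\sqrt tY_j+Z_j)\to0$ as $t\to\infty$, uniformly in the law of $Y_j$. Take expectations in (18) and let $t\to\infty$. This gives the limit of $H(Y|A,S)/N$, with $H(Y_0|M)$ in place of $J$. By (16), $H(Y|X,A,S)/N\to\alpha H(Y_0|U)$. Subtracting proves (2).

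In general, take increasing finite partitions that generate the output $\sigma$-field. Let a hat denote quantization by the $l$-th partition, and put
$$
f_l(u)=D(P(\cdot|u)\|Q)-D(\hat P(\cdot|u)\|\hat Q).
$$
Then $0\le f_l\le C(1+u^2)$ and $f_l\downarrow0$ pointwise. Using $\prod_jQ(\cdot|\hat Y_j)$ as a reference measure gives
$$
0\le I(X;Y|A,S)-I(X;\hat Y|A,S)=I(X;Y|\hat Y,A,S)\le n\,\mathbb Ef_l((AX)_1).
$$
Likewise $0\le I_P(w)-I_{\hat P}(w)\le\mathbb Ef_l(\sqrt{\tilde\rho}G)$ for every $w$. Apply (16) and let $l\to\infty$. ∎

**Proof of Theorem 3.** We prove $L^1$ convergence of the powers and of the information density, for all $t$, by induction on the tree. For a single node this is stability.

Remove a leaf $b$ with parent $a$, and let $\mathcal I^-$ be the limit for the smaller tree. Let $S'$ consist of $S$ and that tree's matrices and observations. Information densities obey the chain rule
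$$
\iota((V,V')|S)=\iota(V|S)+\iota(V'|S,V+Z).
$$
Also, two Gaussian observations of $X^a$ combine by adding their SNRs. Write $\mathbf e_a$ for the $a$-th coordinate vector. By induction, $(X^a,S')$ is stable with profile
$$
s\mapsto\big[\mathcal I^-(t+s\mathbf e_a)-\mathcal I^-(t)\big]/\alpha_a .
$$
Apply (18) to this source and use the chain rule again. The limit for the full tree is
$$
\inf_{s,r}\sup_{v,w}\Big\{\mathcal I^-(t+s\mathbf e_a)+\alpha_aL_{\mu_b}(s,r,v)+\alpha_bJ_{\varphi_b,\tilde\rho_b}(t_b,w)-\frac{\alpha_b}2\log(1+rw)\Big\}.
$$
The first term does not involve $(v,w)$, so substituting the formula for $\mathcal I^-$ gives (3). The MMSE statement follows from (5) and concavity in $t_a$. ∎

## 7. Proof of Theorem 4

### 7.1 Mutual information

For $\varphi=\sqrt{\lambda(\zeta)}\,u$, the function $E(v)$ of §3 equals $\int v/(1+\lambda v)\,d\mu$, and $\sigma(v)=R(-E(v))$. Put $\sigma(0)=\bar\mu$. Since $\mu$ is not a point mass, Jensen's inequality in Lemma 2 is strict. So $\sigma$ is strictly decreasing.

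By (17), the limit is $\inf_s\{i(s)+\Psi(s)\}$. Lemma 2 identifies $\Psi$ on three ranges.

- For $s\ge\sigma(0)$, $\Psi=0$, so $i+\Psi$ is nondecreasing.
- For $s\le\sigma(\rho)$, $\Psi=g(s,\rho)$. Linear estimation gives $i'(s)\le q(s,\rho)$, so $i+\Psi$ is nonincreasing.
- For $s=\sigma(v)$, the unique maximizer is $v$.

In the last range, with $E=E(v)$,
$$
2\Psi(s)=\int\log(1+\lambda v)\,d\mu+\log\frac Ev=\int_0^ER(-z)\,dz-sE .
$$
To check the second equality, use $sE=1-E/v$ and differentiate in $v$; both sides vanish as $v\to0$. This proves (4).

On $[\sigma(\rho),\sigma(0)]$ we have $(i+\Psi)'=i'-E/2$. This is nonpositive at the left endpoint and nonnegative at the right one. So it vanishes at every minimizer.

### 7.2 The MMSE

Let $Y'=\sqrt hX+Z'$. The source $(X,Y')$ is stable with profile $i(s+h)-i(h)$. The argument above gives
$$
\frac{I(X;Y'|Y,A)}N\to f_\mu(h):=\min_s\{i(s+h)+\Psi(s)\}-\min_s\{i(s)+\Psi(s)\},
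$$
with $s\in[\sigma(\rho),\sigma(0)]$. By concavity of $i$, we have $f_\mu(h)\le hE/2$ for any minimizer $E$ of (4). By uniqueness and the envelope theorem, $f_\mu(h)/h\to E_*/2$ as $h\downarrow0$. From (5),
$$
\operatorname{mmse}(X|Y,Y',A)\le\frac2hI(X;Y'|Y,A)\le\operatorname{mmse}(X|Y,A).\tag{19}
$$
Hence $\liminf\operatorname{mmse}(X|Y,A)/N\ge E_*$.

For the upper bound, we degrade the data slightly so that $Y'$ has little effect. By conditioning along subsequences, we may assume that the eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ are deterministic. The data are then equivalent to $O$ and $(\sqrt{\lambda_j}U_j+Z_j)_j$, where $U=OX$.

Fix a small $\delta>0$ such that $k_0=\#\{j:\lambda_j\ge\delta\}\ge2\delta N$ for large $N$. For $k_0-\delta N\le k<k_0$ and $t\in[1-\delta,1]$, put
$$
Y_j^t=\sqrt{t\lambda_j}\,U_j+Z_j,\qquad D=(O,Y_1^t,\dots,Y_k^t),\qquad f(k,t)=I(X;Y'|D).
$$
Then $0\le f\le h\rho N/2$. Let $\Delta_j=\operatorname{mmse}(U_j|D)-\operatorname{mmse}(U_j|D,Y')\ge0$. By (5) and the chain rule,
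$$
-\partial_tf=\frac12\sum_{j\le k}\lambda_j\Delta_j,\qquad f(k,t)-f(k+1,t)=I(Y';Y_{k+1}^t|D).
$$
Averaging over $(k,t)$ produces a pair for which
$$
\frac1N\sum_{j\le k}\Delta_j+I(Y';Y_{k+1}^t|D)\le C_\delta h .
$$

For $j>k$, symmetry gives $\Delta_j=\Delta_{k+1}$. Let $P_1$ and $P_0$ be the conditional laws of $Y_{k+1}^t$ given $(D,Y')$ and given $D$. Then
$$
t\lambda_{k+1}\Delta_{k+1}=\mathbb E\Big(\int y\,d(P_1-P_0)\Big)^2\le\mathbb E\Big[\|P_1-P_0\|_1\int y^2d(P_1+P_0)\Big]\le C_\delta\sqrt h .
$$
The last step uses Cauchy–Schwarz, Pinsker's inequality and the bounded fourth moment. Since $D$ is a degraded form of the data, (19) applied to $D$ gives, for $h\le1$,
$$
\frac{\operatorname{mmse}(X|Y,A)}N\le\frac{\operatorname{mmse}(X|D)}N\le\frac{2f(k,t)}{hN}+C_\delta\sqrt h .
$$

Along a further subsequence, the spectrum of the degraded design tends to some $\mu'$ with $W_1(\mu',\mu)\le C\delta$. For small $\delta$, $\mu'$ is not a point mass. The first term on the right then tends to $2f_{\mu'}(h)/h\le E'$, where $E'$ is a minimizer of (4) for $\mu'$.

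Parametrized by $v\in[0,\rho]$, the potential in (4) is jointly continuous in $(v,\mu)$. Since $E_*$ is unique, $E'\to E_*$ as $\delta\to0$, uniformly over such $\mu'$. Letting $h\to0$ and then $\delta\to0$ completes the proof. ∎

**Scope.** The results concern real matrices and give no rate of convergence. For nonlinear models we identify the MMSE of a node only when it has a Gaussian observation, however weak. Without one, sign symmetries such as that of phase retrieval can change the answer.
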